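\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Closed Ends in Scalar Curvature Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the existence side of the minimal hypersurface method. We start from a $\scal>0$-manifold of arbitrary dimension and descend to a slice of dimension at most eleven. We show that the descent can be made to end on a \emph{smooth closed} $\scal>0$-manifold in the correct bordism class, although the hypersurfaces met on the way may be singular.

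We first review what is known. Then we state the results, explain the plan of the proof and collect the tools we quote.

\subsection{Classical and Recent Techniques}

\noindent\textbf{A. Smooth Heredity.}
Schoen and Yau \cite{SY1} showed that a smooth two-sided stable minimal hypersurface in a $\scal>0$-manifold admits a $\scal>0$-metric. Hence the cap product with a class in $H^1$ preserves the property of being represented by a $\scal>0$-manifold, as long as minimizers are smooth; see \cite{Sch}. By Chodosh, Mantoulidis, Schulze and Wang \cite{CMSW}, they are generically smooth in ambient dimension at most $11$. For oriented $N$ of dimension at least five, surgery theory then shows that $N$ admits $\scal>0$ whenever $N\times T^m$ does, provided $\dim N+m\le 11$. The case $m=1$, in all dimensions $\ge5$, is Rosenberg's $S^1$-stability conjecture \cite{R}.

\medskip\noindent\textbf{B. Open Ends and Doublings.}
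For a minimizer $H$ with singular set $\Sigma$, the main theorems of Lohkamp's paper \cite{L} provide a $\scal>0$-metric with mean convex boundary on the complement of a small neighborhood of $\Sigma$, and a $\scal>0$-metric on its double. The first of these manifolds is not closed. The second is null-homologous under its natural map to the ambient space. So neither is a closed representative of $[H]$.

\medskip\noindent\textbf{C. Obstructions in All Dimensions.}
Conformal blow-ups of $\Sigma$ led to proofs of the positive mass theorem by Bi, Hao, He, Shi and Zhu \cite{BHHSZ} up to dimension $19$ and by Brendle and Wang \cite{BW} in all dimensions. Bi and Zhu \cite{BZ} carried singular sets of codimension seven through a whole tower of slicings. They obtained the obstruction for enlargeable manifolds, and Jia \cite{J} extended their method to the Schoen--Yau--Schick obstruction. These results use slices of dimension at most two, and with singular sets of codimension seven one can expect smooth slices only up to dimension six. There are also rational results in all dimensions \cite{MWXYZ,O}, which do not see torsion.

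\medskip\noindent\textbf{D. Products.}
Xu \cite{X} has announced, by a different method, stability under products with tori for manifolds of vanishing Euler characteristic. LeBrun \cite{LB} gave four-dimensional counterexamples to that form of the statement. The announcement overlaps with Theorem 2 below, and we neither use nor assess it. Our main result, Theorem 1, assumes no product structure.

\subsection{Statement of Results}

A \emph{tangential structure} is a fibration $\cB\to BSO$. A $\cB$-structure on a manifold is a lift of its stable tangent bundle. Co-oriented hypersurfaces and regular fibers of maps to $\R^m$ inherit $\cB$-structures. We call a class in the bordism group $\Omega^\cB_j$ \emph{positive} if it is represented by a closed, possibly empty, $\scal>0$-manifold. The positive classes form a subgroup. We write $D^m(L)\subset\R^m$ for the open ball of radius $L$.

\begin{theorem}[\textbf{Smooth Descent}]\label{t1}
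For every $m\ge1$ there is a constant $L_m$ with the following property. Let $X^{j+m}$ be a Riemannian $\cB$-manifold without boundary with $\scal\ge1$. Let $\Phi:X\to D^m(L_m)$ be a proper smooth map with $|d\Phi|\le1$. Then the class in $\Omega^\cB_j$ of a regular fiber of $\Phi$ is positive in each of the following cases:
\begin{enumerate}
\item[(i)] $2\le j\le10$ and $\cB$ is arbitrary;
\item[(ii)] $j=11$ and $\cB=BG\times K$, where $G=SO$ or $G=Spin$ and $K$ is a connected CW complex.
\end{enumerate}
In particular, let $M^{j+m}$ be a closed oriented $\scal>0$-manifold, $2\le j\le11$, and let $\alpha_1,\dots,\alpha_m\in H^1(M;\Z)$. Then $(\alpha_1\cup\dots\cup\alpha_m)\cap[M]\in H_j(M;\Z)$ is represented by a closed $\scal>0$-manifold mapping to $M$.
\end{theorem}

The condition $j+m\le11$ of the smooth theory is thus replaced by $j\le11$. The ambient dimension is unrestricted, and slices of dimension $11$ are reached, where generic smoothness is unknown even for $m=1$.

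\begin{theorem}[\textbf{Stability}]\label{t2}
Let $N$ be a closed connected oriented manifold with $5\le\dim N\le11$. If $\dim N=11$, assume that $N$ is spin or that its universal cover is not spin. Then the following are equivalent:
\begin{enumerate}
\item[(a)] $N$ admits a $\scal>0$-metric;
\item[(b)] $N\times T^m$ admits a $\scal>0$-metric for some $m\ge1$;
\item[(c)] $N\times\R^2$ admits a complete metric with $\scal\ge1$.
\end{enumerate}
\end{theorem}

The implication (c)$\Rightarrow$(a) was conjectured by Rosenberg and Stolz \cite{RS}; see \cite{CRZ} for total dimension at most seven. The last theorem turns the doubling of \cite{L} into a representative of $[H]$. It holds in every dimension.

\begin{theorem}[\textbf{Closed Ends}]\label{t3}
Let $H^n$, $n\ge3$, be a homologically area minimizing cycle of multiplicity one in a closed connected oriented $\scal>0$-manifold $M^{n+1}$. Suppose that the inclusion into $M$ of some neighborhood of the singular set $\Sigma$ is null-homotopic, as is the case when $\Sigma$ is totally disconnected. Then $[H]\in H_n(M;\Z)$ is represented by a closed $\scal>0$-manifold.
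\end{theorem}

\noindent\textbf{Remark (What Remains Open).}
The statement one would like is Theorem \ref{t1} for all $j$ and all $\cB$. We do not prove it. For $j\ge12$ the known bounds allow a generic fiber to meet $\Sigma$ in a set carrying essential loops, and our way of closing the ends then fails. For $j=11$ it does not cover non-spin manifolds with spin universal cover.

\subsection{Outline of the Strategy}

\noindent\textbf{A. Minimizers instead of Bubbles.}
In a wide band one normally descends along a $\mu$-bubble. The theorem of \cite{CMSW}, however, concerns area minimizers. We therefore use the bubble only to cut out a smooth domain, and then change the weight so that its boundary becomes mean convex. Weighted area minimizers cannot leave this domain, and \cite{CMSW} applies to them.

\medskip\noindent\textbf{B. Long Necks.}
For $j\le10$ the generic singular set misses some fiber, but may come very close to it. To recover a large ball of fibers we insert a long neck around $\Sigma$. The potential we use and the idea of choosing fibers transversally to $\Sigma$ come from \cite{BW,BZ}. We replace the conformal blow-up of those papers by the stretching of a graph. This keeps the coefficient in the curvature inequality fixed, so that step A can be repeated any number of times.

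\medskip\noindent\textbf{C. Closing the Ends.}
For $j=11$ a generic fiber meets $\Sigma$ in a totally disconnected set, near which the map to $K$ can be made constant. We double along the neck, as in \cite{L}, but send the second half to a point. Such collapsing is familiar from degree arguments. Here it changes the bordism class only by a class of a point, and these are positive in dimension $11$.

\medskip\noindent\textbf{D. Organization of the Paper.}
Chapter 2 constructs the necks. Chapter 3 carries out the descent and proves the theorems. Chapter 4 proves the result on mean convex cuts needed in step A. No result of \cite{L} is used.

\subsection{Setup and Notations}

The mean curvature of a boundary with outward normal $\nu$ is $\mc=\dv\nu$, so Euclidean balls have $\mc>0$. A \emph{weight} is a smooth function $f$. We set
\[
\Delta_f=\Delta+\langle\nabla f,\nabla\,\cdot\,\rangle,\qquad
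\scal_f=\scal-2\Delta f-|\nabla f|^2,\qquad \mc_f=\mc+\p_\nu f .
\]
For compactly supported $\varphi$ on a manifold $X$, possibly with boundary, put
\[
\cQ(\varphi)=\int_X\big(4|\nabla\varphi|^2+\scal\,\varphi^2\big)+2\int_{\p X}\mc\,\varphi^2 .
\]
Direct computation gives
\begin{gather}
\cQ(e^{f/2}\phi)=\int_X\big(4|\nabla\phi|^2+\scal_f\phi^2\big)e^f+2\int_{\p X}\mc_f\,\phi^2e^f,\label{e:Q}\\
\scal_{f+2\log\phi}=\scal_f-4\,\Delta_f\phi/\phi\qquad(\phi>0).\label{e:w}
\end{gather}
A manifold without boundary is \emph{$\kappa$-positive} if $\cQ(\varphi)\ge\kappa\int\varphi^2$ for all such $\varphi$. Here always $\kappa>0$. This is Gromov's torically stabilized curvature condition \cite{G2}.

If $\cQ(\varphi)\ge\int q\varphi^2$ for a smooth function $q$, then there is a weight with $\scal_f\ge q$. This follows from \eqref{e:w}, using a positive solution \cite{FS} on open components and the first eigenfunction on closed ones. A closed $\kappa$-positive $j$-manifold admits $\scal>0$. For $j\ge3$ this holds because $4<4(j-1)/(j-2)$, and for $j=2$ by Gauss--Bonnet.

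\medskip\noindent\textbf{Bubbles.}
Let $h$ be a smooth function on $X^{n+1}$. A \emph{bubble} is the boundary $H$ of a set $E$ that minimizes $\int_{\p E}e^f-\int_Ehe^f$ under compactly supported changes. It is smooth outside a closed set $\Sigma$ of dimension at most $n-7$, and $\mc_f=h$ on $H\setminus\Sigma$. The second variation formula and the Gauss equation give, for $\phi\in C_c^\infty(H\setminus\Sigma)$,
\[
2\int_H|\nabla\phi|^2e^f\ge\int_H\big(\scal^X_f-\scal^H_f+|A|^2+h^2+2\p_\nu h\big)\phi^2e^f .
\]
By \eqref{e:Q} this implies
\begin{equation}\label{e:desc}
\cQ_H(e^{f/2}\phi)\ge\int_H\Big(2|\nabla\phi|^2+\big(\scal^X_f+h^2-2|\nabla h|\big)\phi^2\Big)e^f .
\end{equation}
The cycles of Theorem \ref{t3} have the same properties with $f=h=0$, and we count them as bubbles.

The \emph{regularity scale} $r_H(y)$ is the supremum of all $r\le1$ such that $H\cap B_r(y)$ is smooth with $|A|\le1/r$. It is zero on $\Sigma$. We put $Z_r=\{y\in H: r_H(y)\le r\}$.

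\medskip\noindent\textbf{Quoted Results.}
Besides the standard regularity theory we use the following.
\begin{itemize}
\item[\textbf{(G)}] \cite{CMSW}. Let $M^{n+1}$ be a closed oriented Riemannian manifold and $0\ne\alpha\in H_n(M;\Z)$. There are arbitrarily $C^\infty$-small perturbations of the metric for which every minimizer in $\alpha$ is smooth if $n\le10$, and has a singular set of Hausdorff dimension less than $n-10$ if $n\ge11$.
\item[\textbf{(P)}] \cite{CN}. For an area minimizing boundary in $B_4\subset\R^{n+1}$, $n\ge 7$, and $\eta>0$, the set $Z_r\cap\overline{B_1}$ is covered by $C(n,\eta)\,r^{7-n-\eta}$ balls of radius $r$.
\item[\textbf{(B)}] \cite{GL,SY1}, in the form given in \cite{EF}. Let $N$ be a closed connected $\cB$-manifold, $\dim N\ge5$, whose structure map $N\to\cB$ is $2$-connected. If $[N]$ is positive, then $N$ admits $\scal>0$.
\end{itemize}
Constants $c,C>0$ may depend on the fixed geometric data, but not on the small parameters $r$ and $\ve$.

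\section{Long Necks along Singular Sets}

We build superharmonic potentials from the packing estimate. Then we use them to open a neck of any prescribed length around $\Sigma$.

\subsection{Packings and Potentials}

Let $H^n$, $n\ge7$, be a compact bubble.

\begin{lemma}[\textbf{Packings}]\label{pack}
For $r\le1$ and $R\ge r$, a ball of radius $R$ contains at most $C(R/r)^{n-6}$ points of any $r$-separated subset of $Z_r$.
\end{lemma}

\begin{proof}
By (P) there is a small $\theta>0$ such that, for every Euclidean minimizing boundary, $Z_{2\theta}\cap\overline{B_1}$ is covered by $\theta^{6-n}$ balls of radius $\theta/2$. Rescalings of $H$ by large factors subconverge to such boundaries, smoothly near regular points of the limit. So for all small $R$ and all $x$, the set $Z_{\theta R}\cap B_R(x)$ is covered by $\theta^{6-n}$ balls of radius $\theta R$. Now iterate, and use the compactness of $H$ for the remaining radii.
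\end{proof}

The same compactness argument shows that, for small $r$ and $y\in H\setminus Z_r$, the set $H\cap B_{cr}(y)$ is a single graph of small slope.

\begin{lemma}[\textbf{Potentials}]\label{pot}
Let $Z\subset Z_r$ be compact and non-empty, $r\le 1$, and $d=\dist(\cdot,Z)$. On a fixed compact neighborhood of $H$ there are smooth positive functions $\psi_r$, $G_r$ such that
\begin{enumerate}
\item[(a)] $\psi_r\le C(1+d/r)^{-3}$, while $\psi_r\ge c$ and $G_r\ge c\,r^{-2}$ on $\{d\le12r\}$;
\item[(b)] $|\nabla\psi_r|\le C\psi_r/(r+d)$, \ $|\nabla\psi_r|^2\le C\psi_rG_r$ \ and \ $|\nabla^2\psi_r|\le Cr^{-2}$;
\item[(c)] for any fixed $C_1$ and all tangent hyperplanes $P$,
\[
-\tr_P\nabla^2\psi_r-C_1|\nabla\psi_r|\ge G_r-C\psi_r .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Embed the neighborhood isometrically in a Euclidean space. Let $\{x_i\}$ be a maximal $r$-separated subset of $Z$, and set
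\[
\theta_i=\Big(1+\frac{|x-x_i|^2}{r^2}\Big)^{-(n-3)/2},\qquad
\psi_r=\sum_i\theta_i,\qquad G_r=\sum_i\frac{\theta_i}{r^2+|x-x_i|^2}.
\]
Summing over dyadic shells with Lemma \ref{pack} gives the upper bound in (a). The nearest $x_i$ gives the lower bounds. The Euclidean derivatives satisfy
\[
|D^k\theta_i|\le C_k\,\theta_i\,(r^2+|x-x_i|^2)^{-k/2},
\]
and (b) follows, using Cauchy--Schwarz for the second inequality. For every $n$-plane $P$ one computes $-\tr_PD^2\psi_r\ge(n-3)G_r$. The Riemannian Hessian differs from the Euclidean one by at most $C|D\psi_r|\le C\sqrt{\psi_rG_r}$. Since $n-3>1$, this gives (c).
\end{proof}

\subsection{Stretching by Graphs}

\begin{proposition}[\textbf{Long Necks}]\label{neck}
Let $H^n$ be a compact bubble with $h=0$ and induced metric $g$, and let $\scal_f\ge\kappa$ in the ambient space near $H$. Let $V$ be a neighborhood of $\Sigma$ in $H$ and $\Lambda\ge1$. Then there are an open set $Y$ with $H\setminus V\subset Y\subset H\setminus\Sigma$, a $\kappa/8$-positive metric $\tilde g\ge g$ on $Y$, and a proper smooth function $\tau:Y\to[0,1)$ such that
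\[
|d\tau|_{\tilde g}\le1/\Lambda,\qquad\{\tau>0\}\subset V,\qquad \tilde g\ge\Lambda^2g\ \text{ on }\{\tau>0\}.
\]
\end{proposition}

\begin{proof}
If $\Sigma=\emptyset$, take $Y=H$, $\tilde g=g$ and $\tau=0$. So let $\Sigma\ne\emptyset$ and $d=\dist(\cdot,\Sigma)$.

\medskip\noindent\textbf{Step 1: A large curvature bound near $\Sigma$.}
Apply Lemma \ref{pot} with $Z=\Sigma$ and put $\psi=\sum_{k\ge0}4^k\psi_{2^{-k}}$. This function is smooth off $\Sigma$. The mean curvature of $H$ is bounded, so on $H\setminus\Sigma$
\[
c\,d^{-2}\le\psi\le C\,d^{-2},\qquad|\nabla\psi|\le C\psi/d,\qquad-\Delta_f\psi\ge c\psi^2-C\psi .
\]
Put $\Psi=1+\delta\psi$. The inequality $\kappa-\Delta_f\Psi/\Psi\ge\frac\kappa2\Psi$ is equivalent to $\frac\kappa2-\delta\Delta_f\psi\ge\frac\kappa2\delta^2\psi^2$, so it holds for some small $\delta>0$, which we fix. Expanding $|\nabla\phi-\frac12\phi\nabla\log\Psi|^2\ge0$ and integrating by parts gives
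\[
2\int|\nabla\phi|^2e^f\ge\int\Big(-\frac{\Delta_f\Psi}{\Psi}+\frac12|\nabla\log\Psi|^2\Big)\phi^2e^f .
\]
Together with \eqref{e:desc}, this yields a weight $f_1$ on $H\setminus\Sigma$ with
\begin{equation}\label{e:big}
\scal_{f_1}\ge\tfrac\kappa2\Psi+\tfrac12|\nabla\log\Psi|^2 .
\end{equation}

\noindent\textbf{Step 2: The graph.}
Put $\gamma=\sqrt{\kappa/2}$ and $\sigma=\gamma/(4\pi)$. We have $|\nabla\log\Psi|\le C\sqrt\Psi$. So a suitable slowly increasing function $s$ of $\log\Psi$ is a proper function $H\setminus\Sigma\to[0,\infty)$ with
\[
|\nabla s|\le\sigma\sqrt\Psi,\qquad\{s>0\}\subset V\cap\{\Psi\ge\Lambda^2\}.
\]
Embed a compact smooth domain containing $\{s\le7\}$ in a closed manifold $Y_1$. Extend $g$, $f_1$, $\Psi>0$ and $s$ smoothly, with $s>6$ outside that domain.

Let $\eta(y)=\gamma\tan(\pi y/2)$ for $|y|<1$. For $0<\ve\le\sigma$ consider on $Y_1$ the equation
\begin{equation}\label{e:graph}
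e^{-f_1}\dv\Big(e^{f_1}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)=\sqrt\Psi\;\eta(\ve u-s).
\end{equation}
For $y_0<1$ close to $1$, the functions $(s\pm y_0)/\ve$ are a supersolution and a subsolution. Between them the right side has a positive $u$-derivative, so the maximum principle bounds $|\nabla u|$. The continuity method then gives a smooth solution with $|\ve u-s|<1$, as for the regularized Jang equation in \cite{SY2}.

The graph of $u$ in $Y_1\times\R$ is a bubble for the weight $f_1$ and the function $h(x,t)=-\sqrt\Psi\,\eta(\ve t-s)$. Indeed, $h$ decreases in $t$, so the upward unit normal, extended independently of $t$, calibrates the subgraph. Over $\{s<6\}$ we have $|\nabla s|+\ve\le2\sigma\sqrt\Psi$, and $4\sigma\eta'=\frac12(\gamma^2+\eta^2)$. Hence
\[
2|\nabla h|\le|h|\,|\nabla\log\Psi|+4\sigma\Psi\eta'\le h^2+\tfrac12|\nabla\log\Psi|^2+\tfrac\kappa4\Psi .
\]
Let $g_u=g+du^2$ be the metric of the graph. By \eqref{e:desc} and \eqref{e:big}, for $\varphi=e^{f_1/2}\phi$ supported in $\{s<6\}$,
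\begin{equation}\label{e:gr2}
\cQ_{g_u}(\varphi)\ge\int\big(2|\nabla\phi|^2+\tfrac\kappa4\Psi\phi^2\big)e^{f_1}.
\end{equation}

\noindent\textbf{Step 3: A slow conformal change.}
The function $y=\ve u$ satisfies $|y-s|<1$ and $|\nabla y|_{g_u}\le\ve$. Let $Y=\{y<5\}$. It lies in $\{s<6\}$ and contains $H\setminus V$. Fix a function $\theta=\theta(y)$ which is $0$ for $y\le1$ and increases to the constant $\log\Lambda$ for $y\ge2$. Put $\tilde g=e^{2\theta}g_u$. Where $y\ge1$ we have $s>0$, so $e^{2\theta}\le\Psi$ everywhere on $Y$.

For $\tilde\varphi=e^{-(n-2)\theta/2}\varphi$ the conformal transformation law reads
\[
\cQ_{\tilde g}(\tilde\varphi)=\cQ_{g_u}(\varphi)+\int\big(4\varphi\langle\nabla\varphi,\nabla\theta\rangle-(n-2)|\nabla\theta|^2\varphi^2\big).
\]
Here $|\nabla\theta|\le C\ve$, and $|\nabla f_1|\le C$ on the fixed compact set $\{s\le6\}$. So the last integral is at least $-\int(2|\nabla\phi|^2+C\ve\phi^2)e^{f_1}$. For small $\ve$, \eqref{e:gr2} gives
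\[
\cQ_{\tilde g}(\tilde\varphi)\ge\frac\kappa8\int e^{2\theta}\varphi^2\,dv_{g_u}=\frac\kappa8\int\tilde\varphi^2\,dv_{\tilde g}.
\]
Finally let $\tau$ be a fixed smooth function of $y$ which vanishes for $y\le2$ and increases strictly to $1$ on $[2,5]$. Then $|d\tau|\le C\ve$, and all assertions hold for small $\ve$.
\end{proof}

\section{Scal$>$0-Heredity with Closed Ends}

We now combine the necks with mean convex cuts and generic regularity to lower the codimension of the fiber one step at a time.

\subsection{Cuts, Doubles and Generic Minimizers}

The following result is proved in Chapter 4. We set $L_0=250$.

\begin{proposition}[\textbf{Mean Convex Cuts}]\label{cut}
Let $X^{n+1}$, $n\ge2$, be $\kappa$-positive. Let $X_0\subset X$ be a compact set whose $L_0\kappa^{-1/2}$-neighborhood has compact closure. Then this neighborhood contains a compact smooth domain $\Omega$, with $X_0$ in its interior, which carries a weight $f$ such that
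\[
\scal_f\ge\kappa/2\ \text{ on }\Omega,\qquad\mc_f>0\ \text{ on }\p\Omega .
\]
\end{proposition}

We need two consequences of mean convexity.

\begin{lemma}[\textbf{Doubling}]\label{dbl}
Let $\Omega$ be compact with $\scal_f\ge\kappa$ and $\mc_f\ge0$, and fix a collar of $\p\Omega$. The double $D\Omega$ has a smooth $\kappa/2$-positive metric and a smooth $1$-Lipschitz map $\pi:D\Omega\to\Omega$. This map is the usual folding outside the doubled collar and sends the doubled collar into the collar.
\end{lemma}

\begin{proof}
Write the metric near $\p\Omega$ as $dt^2+g_t$, $t\ge0$. Let $\sigma$ be a smooth even convex function with $\sigma(t)=|t|$ for $|t|\ge\ve$. On the doubled collar use $dt^2+g_{\sigma(t)}$ and $\pi(x,t)=(x,\sigma(t))$. As $|\sigma'|\le1$, the map $\pi$ is $1$-Lipschitz.

For $|t|\le\ve$ the scalar curvature is $O(1)+(2\mc+O(\ve))\,\sigma''$, and $\int\sigma''=2$. Hence $\cQ(\varphi)$ differs from the sum of the forms $\cQ$ of the two halves by $o(1)\|\varphi\|^2_{H^1}$ as $\ve\to0$. By \eqref{e:Q} that sum dominates both $\kappa\|\varphi\|^2_{L^2}$ and $c\|\varphi\|_{H^1}^2$. The claim follows for small $\ve$.
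\end{proof}

\begin{lemma}[\textbf{Generic Separators}]\label{gen}
Let $\Omega^{n+1}$ be compact and oriented, with $\mc_f>0$ on $\p\Omega=\p_-\sqcup\p_+$. After an arbitrarily $C^\infty$-small change of the metric there is a set $E$ such that
\begin{enumerate}
\item[(a)] $E$ contains a neighborhood of $\p_-$ and misses a neighborhood of $\p_+$;
\item[(b)] its boundary $H$ in the interior of $\Omega$ is a compact bubble with $h=0$;
\item[(c)] $\Sigma=\emptyset$ if $n\le10$, and $\cH^{n-10}(\Sigma)=0$ if $n\ge11$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is connected and that $\p_\pm\ne\emptyset$. Then $[\p_-]\ne0$ in $H_n(D\Omega;\Z)$. Weighted area is area for $\hat g=e^{2f/n}g$. Extend $\hat g$ smoothly to $D\Omega$, and let $t$ be the signed distance from $\p\Omega$, positive outside $\Omega$. For some $\delta>0$ the levels of $t$ in $[-\delta,\delta]$ are strictly mean convex.

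Multiply the metric by a factor which is $1$ on $\Omega$, is nondecreasing in $t$, and is a large constant on $\{t\ge\delta/2\}$. The levels stay strictly mean convex. Minimizers in $[\p_-]$ have bounded area, so by the monotonicity formula they miss $\{t\ge\delta\}$ once the constant is large. By the maximum principle they then lie in the interior of $\Omega$. Both conclusions persist under small perturbations of the metric. Choose such a perturbation by (G), and let $T$ be a minimizer.

The cycle $T-\p_-$ bounds an integer-valued function $U$. It is constant on the second half of $D\Omega$, and we normalize it to be $0$ there. With the appropriate orientation, $U=1$ near $\p_-$ and $U=0$ near $\p_+$ inside $\Omega$. The mass of $T$ is the sum of the interior perimeters of the sets $\{U\ge k\}$, $k\in\Z$. The interior boundary of $E=\{U\ge1\}$ is homologous to $\p_-$, so by minimality it equals $T$.
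\end{proof}

\subsection{The Descent Step}

Fix $j$ and $\cB$ as in Theorem \ref{t1}. For $j=11$ fix a base point $*\in K$.

\begin{definition}[\textbf{Models}]
A \emph{model} of codimension $m$ and size $L$ is a $1$-positive $\cB$-manifold $X^{j+m}$ without boundary, together with a proper smooth map $\Phi:X\to D^m(L)$ with $|d\Phi|\le1$. Its \emph{class} is the class of a regular fiber. We take it in $\Omega_j^\cB$ if $j\le10$, and in the relative group $\Omega^G_{11}(K,*)$ if $j=11$.
\end{definition}

A model of codimension $0$ is a closed $1$-positive manifold.

\begin{proposition}[\textbf{Descent Step}]\label{step}
From a model of codimension $m\ge1$ and size $L\ge200L_0$ one obtains a model of codimension $m-1$ and size $L/320$ with the same class, up to sign.
\end{proposition}

\begin{proof}
Put $n=j+m-1$.

\medskip\noindent\textbf{Step 1: A generic minimizer.}
Apply Proposition \ref{cut} to $X_0=\{|\Phi|=L/2\}$. We get a domain $\Omega\subset\{L/4<|\Phi|<3L/4\}$. Split its boundary into $\p_-$, where $|\Phi|<L/2$, and $\p_+$, where $|\Phi|>L/2$. Apply Lemma \ref{gen}, with a perturbation so small that $\scal_f\ge1/3$ and $|d\Phi|\le2$ on $\Omega$.

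Add the set $\{|\Phi|<L/2\}\setminus\Omega$ to $E$. Then $E$ has compact closure in $X$, contains $\{|\Phi|\le L/4\}$, and has boundary $H$. Let $H^+=H\cap\{\Phi_m>0\}$, and define
\[
\Phi':H^+\to D^{m-1}(L/4),\qquad\Phi'=\frac{L}{4|\Phi|}\,(\Phi_1,\dots,\Phi_{m-1}).
\]
This map is proper and $|d\Phi'|\le2$. For $m=1$ its target is a point.

\medskip\noindent\textbf{Step 2: A generic fiber.}
For $p\in D^{m-1}(1)$ put $H_p=\Phi'^{-1}(p)$ and $\Sigma_p=\Sigma\cap H_p$.

If $j\le10$, then either $\Sigma=\emptyset$, or $n\ge11$ and $m-1\ge n-10$. In both cases $\Sigma_p=\emptyset$ for almost every $p$.

If $j=11$, then $\cH^m(\Sigma)=0$. By Eilenberg's inequality $\cH^1(\Sigma_p)=0$ for almost every $p$, so the compact set $\Sigma_p$ is totally disconnected.

Choose such a $p$ for which, in addition, the corresponding direction is a regular value of $\Phi/|\Phi|$, both on $\{\Phi\neq0\}$ and on $H\setminus\Sigma$. Let $R$ be the ray in this direction which starts at a regular value $q$ of $\Phi$ with $0<|q|<L/4$. The set
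\[
W=\Phi^{-1}(R)\cap\overline E
\]
is compact. Away from $\Sigma_p$ it is a smooth $\cB$-bordism between $\Phi^{-1}(q)$ and $H_p$.

For $j\le10$ put $U=\emptyset$. For $j=11$, the set $\Sigma_p$ has a neighborhood which is a finite disjoint union of open sets, each contained in a coordinate ball. After a homotopy of the map $X\to K$, we may therefore assume that it equals $*$ on an open neighborhood $U$ of $\Sigma_p$. In both cases compactness gives $\delta>0$ and a neighborhood $V$ of $\Sigma$ in $H$ such that
\begin{equation}\label{e:U}
V\cap H^+\cap\{|\Phi'-p|\le\delta\}\subset U .
\end{equation}

\noindent\textbf{Step 3: Restoring the size.}
Apply Proposition \ref{neck} with this $V$, with $\kappa=1/3$ and with a large $\Lambda$. On $Y\cap H^+$ put
\[
\Phi''=\Big(1+\frac L\delta\,\tau\Big)(\Phi'-p),\qquad X'=\{|\Phi''|<L/8\}\subset Y\cap H^+ .
\]
Where $\tau=0$ we have $|d\Phi''|_{\tilde g}\le2$. Where $\tau>0$, both $|d\Phi'|_{\tilde g}$ and $|d\tau|_{\tilde g}$ are at most $2/\Lambda$. So $|d\Phi''|_{\tilde g}\le2$ everywhere if $\Lambda$ is large.

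The manifold $X'$ is $1/24$-positive, and $(\Phi'',\tau):X'\to D^{m-1}(L/8)\times[0,1)$ is proper. A point of $X'$ with $\tau\ge1/2$ lies in $V$ and has $|\Phi'-p|<\delta$. So \eqref{e:U} gives
\begin{equation}\label{e:deep}
X'\cap\{\tau\ge1/2\}\subset U .
\end{equation}

If $j\le10$, then $U=\emptyset$, so $\tau<1/2$ on $X'$ and $\Phi''$ is proper. Its fiber over $0$ is $H_p$, which is bordant to $\Phi^{-1}(q)$ through $W$. In this case we pass to Step 5.

\medskip\noindent\textbf{Step 4: Closing the ends for $j=11$.}
Apply Proposition \ref{cut} in $X'$ to the compact set $X'_0=\{|\Phi''|\le L/16,\ \tau\le3/4\}$. This is possible because $2\sqrt{24}\,L_0<L/16$ and $\Lambda$ is large. Let $\Omega'$ be the resulting domain. Apply Lemma \ref{dbl} to it with a collar disjoint from $X_0'$, and put
\[
X''=\{x\in D\Omega':|\Phi''(\pi(x))|<L/16\}.
\]
This is a $1/96$-positive $G$-manifold, and $\Phi''\circ\pi$ is a proper map to $D^{m-1}(L/16)$ with differential bounded by $2$.

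Map the first half of $X''$ to $K$ by $\pi$ followed by the given map, and map the second half to $*$. This is continuous. Indeed, $\pi$ sends the points of $X''$ in the doubled collar to $\{\tau>3/4\}$, which lies in $U$ by \eqref{e:deep}.

In $\Omega^G_{11}(K,*)$ one may discard any part of a cycle or of a bordism that is mapped to $*$. The singular points of $W$ lie in $U$. The fiber of $\Phi''\circ\pi$ over $0$ and the set $H_p$ both contain $H_p\cap\{\tau\le3/4\}$. By \eqref{e:U} and \eqref{e:deep}, all their points outside the smaller common part $H_p\cap\{\tau<1/2\}$ are mapped to $*$. A small perturbation of $\Phi''\circ\pi$ in the doubled collar makes $0$ a regular value without affecting this. So $W$ shows that the new fiber and $\Phi^{-1}(q)$ have the same relative class.

\medskip\noindent\textbf{Step 5: Rescaling.}
In both cases we have a $1/96$-positive manifold with a proper map to $D^{m-1}(L/16)$ whose differential is bounded by $2$. Divide the metric by $100$ and the map by $20$.
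\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem \ref{t1}]
Take $L_m=200L_0\cdot320^{m-1}$. A manifold with $\scal\ge1$ is $1$-positive. So $m$ applications of Proposition \ref{step} give a closed $1$-positive manifold $F$ which has the class of the fiber, up to sign. It admits $\scal>0$. This proves (i).

In case (ii) the fiber differs from $\pm[F]$ in $\Omega^G_{11}(K)$ by a class from $\Omega^G_{11}(*)$. Now $\Omega_{11}^{Spin}=0$ \cite{ABP}, and every class in $\Omega^{SO}_{11}$ is positive \cite{GL}. This proves (ii).

For the last assertion we may assume that $M$ is connected. Represent the $\alpha_i$ by a smooth map $M\to T^m$ and lift it to the induced $\Z^m$-cover $X$. The lift is a proper Lipschitz map to $\R^m$ whose regular fibers represent the cap product, up to sign. Rescale the metric and the map, and apply the theorem with $\cB=BSO\times M$.
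\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Product metrics show that (a) implies (b) and (c). For the converse, factor the classifying map of the stable tangent bundle through a $2$-connected map $N\to\cB$. One can take $\cB=BSpin\times B\pi_1N$ if $N$ is spin, and $\cB=BSO\times B\pi_1N$ if the universal cover is not spin. By (B) it suffices to show that $[N]\in\Omega^\cB_j$ is positive.

Under (b), apply Theorem \ref{t1} to the cover $N\times\R^m$ and a small multiple of its projection to $\R^m$, after rescaling the metric.

Under (c), choose a proper smooth function $\ell\ge0$ on $N\times\R^2$ with $|d\ell|\le1/2$. Choose $a$ so large that $\ell<a-L_2$ on $N\times \overline{D^2(1)}$. On the infinite cyclic cover of the compact set $\{|\ell-a|\le L_2\}$, the polar angle $\vartheta$ is a function with bounded gradient. For small $\ve$, Theorem \ref{t1} applies to $\Phi=(\ell-a,\ve\vartheta)$ over $D^2(L_2)$. A regular fiber separates the two ends of the product of $N$ with a ray, so it is $\cB$-bordant to $N$.
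\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
There is a map $c:M\to M$, homotopic to the identity, which equals a point $*$ on a neighborhood $V$ of $\Sigma$. Apply Proposition \ref{neck} with a large $\Lambda$. Then apply Proposition \ref{cut} to $\{\tau\le1/2\}$. We obtain a compact domain $\Omega\subset H\setminus\Sigma$ with $(H\setminus\Omega)\cup\p\Omega\subset V$. By Lemma \ref{dbl} its double admits $\scal>0$. Map the first half by $c$ and the second half to $*$. The resulting cycle represents $[H]$ in $H_n(M,*;\Z)=H_n(M;\Z)$.
\end{proof}

\section{Mean Convex Cuts}

It remains to prove Proposition \ref{cut}. The domain is an inner approximation of a bubble. Near the singularities we make its mean curvature large. Elsewhere its mean curvature may be negative, but a trace inequality lets us correct this by a change of weight.

We scale to $\kappa=1$ and fix a weight with $\scal_f\ge1$. \emph{In this chapter all volume and boundary integrals, except those involving the Jacobian $J$ below, carry the factor $e^f$.}

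\subsection{A Bubble and its Trace Inequality}

Choose a smooth function $\ell$ within $1/2$ of $\dist(\cdot,X_0)-1$, with $|\nabla\ell|\le2$ and with $0$ and $64\pi$ as regular values. On the band $\{0<\ell<64\pi\}$ put
\begin{equation}\label{e:h}
\gamma=\tfrac14,\qquad h=\gamma\cot(\ell/64),\qquad\text{so that}\qquad2|\nabla h|\le\tfrac14(\gamma^2+h^2).
\end{equation}
The function $h$ tends to $+\infty$ and $-\infty$ at the two sides of the band. By the usual barrier argument \cite{G2,Z,CL} there is a set $E\supset\{\ell\le0\}$, with compact closure in $\{\ell<64\pi\}$, whose boundary $H$ is a compact bubble in the open band.

Let $\xi\ge0$ be a Lipschitz function vanishing near $\{\ell\le0\}$. Compare $E$ with $E\setminus\{\xi>a\}$ and integrate over $a>0$. The coarea formula gives
\begin{equation}\label{e:tr}
\int_H\xi\le\int_E\big(|\nabla\xi|+h\xi\big).
\end{equation}

\subsection{Inner Smoothing}

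Smoothing a mean convex set from inside goes back to Gromov \cite{G1}. We need a quantitative version, and we use convexity along hyperplanes as in \cite{W}. Put $d=\dist(\cdot,Z_r)$, with $d=\infty$ if $Z_r=\emptyset$.

\begin{lemma}[\textbf{Inner Smoothing}]\label{sm}
For every small $\ve>0$ and all sufficiently small $r>0$ there is a compact smooth domain $\Omega\subset E$, containing $\{\ell\le0\}$, such that
\begin{enumerate}
\item[(a)] $\mc_f\ge h-\gamma/2$ on $\p\Omega$;
\item[(b)] $\mc_f\ge c\,\ve^2/r$ on $\p\Omega\cap\{d\le8r\}$;
\item[(c)] every Lipschitz function $\xi\ge0$ on $\Omega$ supported in $\{d\ge3r\}\cap\{h\le\gamma\}$ satisfies
\[
\int_{\p\Omega}\xi\le\int_\Omega\big((1+C\ve)|\nabla\xi|+(h+C\ve)\xi\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\psi_r$ and $G_r$ from Lemma \ref{pot} for $Z=Z_r$, and let both be zero if $Z_r=\emptyset$. Put $v=1-\vartheta\psi_r$, where $\vartheta>0$ is small and independent of $r$ and $\ve$, so that $\frac12\le v\le1$. Let $\rho$ be the distance to $H$ in the metric $v^{-2}g$. This metric has curvature $O(r^{-2})$. We work in the shell
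\[
\mathcal N=\{x\in E:\ve^2r/4<\rho(x)<\ve^2r\}.
\]

\noindent\textbf{Step 1: Parallel hypersurfaces.}
Let $x\in\mathcal N$ and let $y\in H$ be a nearest point for $v^{-2}g$. The tangent cones at $y$ lie in a half-space, so $y$ is a regular point. Bend $H$ slightly outward near $y$, keeping it tangent at $y$, so that the segment from $y$ to $x$ has no focal point. The distance $\rho'$ to the bent hypersurface is smooth near the segment. It satisfies $\rho'\ge\rho$ near $x$, with equality at $x$.

The levels of $\rho'$ move inward with $g$-speed $v$. Along the segment their mean curvature in $g$ therefore obeys
\[
\frac{d}{d\rho'}\mc=\tr_{\nu^\perp}\nabla^2v-\mc\,\p_\nu v+v|A|^2+v\operatorname{Ric}(\nu,\nu).
\]
By Lemma \ref{pot} we have $\tr_{\nu^\perp}\nabla^2v\ge\vartheta G_r-C$ and
\[
|\mc\,\p_\nu v|\le v|A|^2+C|\nabla v|^2\le v|A|^2+C\vartheta^2G_r .
\]
For small $\vartheta$ the derivative of $\mc$ is thus at least $\frac\vartheta2G_r-C$. The normal turns at a rate of at most $|\nabla v|\le C/r$, so $\p_\nu f$ changes by at most $C\ve^2$ along the segment. We may make the bending as slight as we wish. So for small $r$ the level of $\rho'$ through $x$ has, at $x$,
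\begin{equation}\label{e:par}
\mc_f\ge h-C\ve^2,\qquad\text{and}\qquad\mc\ge\mu:=c\,\ve^2/r\quad\text{if }d(x)\le9r .
\end{equation}
Riccati comparison also gives $A\ge-C/(\ve^2r)$.

Outside $Z_r$ the bubble is a single graph on the scale $cr$. Hence on $\overline E\cap\{\rho\le\ve r,\ d>r/2\}$ the function $\rho$ is smooth and nearest points are unique. There, in normal coordinates, $v^{-2}g=d\rho^2+g_\rho$ with $g_\rho=(1+O(\ve))g_0$.

\medskip\noindent\textbf{Step 2: Smoothing near $Z_r$.}
Now fix $r$ and $\ve$, and let $C'$ denote constants depending on them. Let $x\in\mathcal N$ with $d(x)<3r$, and put $u=-\rho'$. Since $|\nabla u|=1/v$, we have $|\nabla^2u(\nu,\cdot)|\le C'$. On $\nu^\perp$ we have $\nabla^2u=A/v$. In particular $\nabla^2u\ge-C'$, and the largest eigenvalue of $A$ is at most $\mc+C'$.

If a hyperplane $P$ makes the angle $\alpha$ with $\nu^\perp$, it follows that
\[
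\tr_P\nabla^2u+\Lambda\,\big|du|_P\big|^2\ \ge\ \frac{\mc}{v}\cos^2\alpha-C'\sin\alpha+\Lambda\sin^2\alpha\ \ge\ \frac\mu{2v},
\]
provided $\Lambda$ is large. Put $F=e^{-\Lambda\rho}$ and $F_1=\Lambda F/v$. Then $F_1$ is continuous and $|\nabla F|=F_1$ almost everywhere. At each such $x$, the function $e^{\Lambda u}$ supports $F$ from below and satisfies
\begin{equation}\label{e:psh}
\nabla^2e^{\Lambda u}\ge-C',\qquad\tr_P\nabla^2e^{\Lambda u}\ge\tfrac\mu2F_1\quad\text{for all }P .
\end{equation}

Choose finitely many vector fields spanning all tangent spaces near $H$. Let $\varphi_a$ be the time-one flow of their linear combination with coefficients $a$. Average $F\circ\varphi_a$ against a smooth probability density supported in $|a|\le\delta$. The result $F_\delta$ is smooth, because $a\mapsto\varphi_a(x)$ is a submersion.

As $\delta\to0$, we have $F_\delta\to F$ uniformly, and in $C^2$ where $F$ is smooth. Moreover $|\nabla F_\delta|\le F_1+o(1)$. The inequalities \eqref{e:psh} pass to $F\circ\varphi_a$ up to errors $o(1)$. For the second one, use that $\nabla^2e^{\Lambda u}+C'g$ is nonnegative and that $\varphi_a$ tends to the identity in $C^2$. They pass to the average by Fatou's lemma, applied to second differences along geodesics.

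Let $\tilde F$ be obtained from $F_\delta$ on $\{d\le r\}$ and $F$ on $\{d\ge2r\}$ by a fixed cut-off in between, where $F$ is smooth. For small $\delta$, on the middle part of the shell within $\{d\le2r\}$,
\[
\tr_P\nabla^2\tilde F\ge\tfrac\mu4F_1,\qquad|\nabla\tilde F|\le2F_1 .
\]
So the regular levels of $\tilde F$ have $\mc\ge\mu/8$ there. By Sard's theorem choose $t\in(\frac12\ve^2r,\frac34\ve^2r)$ such that $e^{-\Lambda t}$ is a regular value. Let $\Omega$ be the union of $E\cap\{\rho\ge\ve^2r\}$ and $\mathcal N\cap\{\tilde F\le e^{-\Lambda t}\}$. It is a smooth domain and agrees with $E\cap\{\rho\ge t\}$ on $\{d\ge2r\}$. Together with \eqref{e:par}, this gives (a) and (b) for small $\ve$ and $r$.

\medskip\noindent\textbf{Step 3: Traces.}
On $\overline E\cap\{d>5r/2\}$ define a map $\Theta$ into $\Omega$ as follows. In the normal coordinates of Step 1 it compresses $\rho\in[0,\ve r]$ affinely onto $[t,\ve r]$, and it is the identity for $\rho\ge\ve r$. It is injective and sends $H$ to $\p\Omega$. It moves points by at most $t$, and its differential is an isometry up to a factor $1+C\ve$.

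For $\xi$ as in (c), the support of $\xi$ lies in the image of $\Theta$, and $\xi\circ\Theta$ extends by zero to a Lipschitz function on $\overline E$. The functions $h$ and $f$ are bounded and Lipschitz near $\overline E\cap\{h\le\gamma\}$. So \eqref{e:tr} applied to $\xi\circ\Theta$ gives (c).
\end{proof}

\subsection{The Robin Problem}

\begin{proof}[Proof of Proposition \ref{cut}]
Take $\Omega$ from Lemma \ref{sm}. We claim that, if $\ve$ and then $r$ are small, every $\phi\in C^\infty(\Omega)$ satisfies
\begin{equation}\label{e:robin}
\int_\Omega\big(4|\nabla\phi|^2+\scal_f\phi^2\big)+\int_{\p\Omega}(2\mc_f-\gamma)\phi^2\ge\frac12\int_\Omega\phi^2 .
\end{equation}

Put $b=\max(\gamma-h,0)$, extended by zero to $\{\ell\le0\}$. This function is bounded and Lipschitz on $\overline E$. Where $b>0$ we have $h=\gamma-b$. So \eqref{e:h} gives
\begin{align*}
4b|\phi||\nabla\phi|+2|\nabla b|\phi^2+2hb\,\phi^2
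&\le3|\nabla\phi|^2+\big(-\tfrac5{12}b^2+2\gamma b+\tfrac12\gamma^2\big)\phi^2\\
&\le3|\nabla\phi|^2+3\gamma^2\phi^2 .
\end{align*}
Let $\chi$ be a cut-off with $\chi=0$ on $\{d\le3r\}$, $\chi=1$ on $\{d\ge4r\}$ and $|\nabla\chi|\le1/r$. Lemma \ref{sm}(c) for $\xi=\chi b\phi^2$ yields
\begin{equation}\label{e:main}
2\int_{\p\Omega}\chi b\phi^2\le\int_\Omega\Big((3+C\ve)|\nabla\phi|^2+\big(\tfrac3{16}+C\ve\big)\phi^2\Big)+\frac Cr\int_{\Omega\cap\{d\le4r\}}\phi^2 .
\end{equation}

We estimate the last term. A point of $\Omega$ with $d\le4r$ lies on a minimizing normal segment of length at most $4r$, which starts at a point of $\p\Omega$ with $d\le8r$. Since $\mc\ge-C$ on $\p\Omega$, the Jacobian $J$ of the normal exponential map satisfies $J(s)\le CJ(s')$ for $s'\le s$ along this segment. Hence
\[
\phi(s)^2J(s)\le C\phi(0)^2+Cs\int_0^s|\nabla\phi|^2J .
\]
Integration over the segments gives
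\begin{equation}\label{e:last}
\frac1r\int_{\Omega\cap\{d\le4r\}}\phi^2\le C\int_{\p\Omega\cap\{d\le8r\}}\phi^2+Cr\int_\Omega|\nabla\phi|^2 .
\end{equation}

On $\p\Omega\cap\{d>8r\}$, Lemma \ref{sm}(a) gives $2\mc_f-\gamma\ge-2b=-2\chi b$. On $\p\Omega\cap\{d\le8r\}$, Lemma \ref{sm}(b) shows that $2\mc_f-\gamma$ exceeds any fixed constant once $r$ is small. It therefore absorbs the boundary term from \eqref{e:last}. By \eqref{e:main} and $\scal_f\ge1$, the left side of \eqref{e:robin} is at least
\[
\int_\Omega\Big((1-C\ve-Cr)|\nabla\phi|^2+\big(\tfrac{13}{16}-C\ve\big)\phi^2\Big).
\]
This proves \eqref{e:robin}.

On each component of $\Omega$ let $\phi_1>0$ be the first eigenfunction of the form in \eqref{e:robin}. It is smooth up to the boundary and satisfies
\[
-4\Delta_f\phi_1+\scal_f\phi_1\ge\tfrac12\phi_1\ \text{ on }\Omega,\qquad
4\p_\nu\phi_1+(2\mc_f-\gamma)\phi_1=0\ \text{ on }\p\Omega .
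\]
By \eqref{e:w}, the weight $f'=f+2\log\phi_1$ has $\scal_{f'}\ge1/2$. Its boundary mean curvature is $\mc_{f'}=\gamma/2>0$. Finally $X_0\subset\{\ell<0\}\subset\Omega$, and $\Omega\subset\{\ell<64\pi\}$ lies in the $L_0$-neighborhood of $X_0$.
\end{proof}

\end{document}
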